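\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newtheorem{defi}[rmk]{Definition}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{Prop}[rmk]{Proposition}
\newtheorem{lem}[rmk]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\h}{{\rm h}}
\newcommand{\tz}{\tilde\zeta}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Wellposedness of ideal Hall and electron MHD]{Wellposedness of ideal Hall and electron magnetohydrodynamics in the absence of magnetic nulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

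\begin{abstract}
We study the Hall and electron MHD equations without any dissipation. In two and a half dimensions, periodic domains included, we prove local well-posedness for all smooth data whose in-plane magnetic field stays away from zero. In $\R^3$, we construct smooth solutions without the nontrapping condition on whistler rays. We also show that generic smooth data which are symmetric about a magnetic X-point have no regular solution, even for a short time.
\end{abstract}

\maketitle
\tableofcontents

\section{Presentation of the models and main results}

\subsection{Introduction}
At small scales, the magnetic field of a plasma is carried by the electrons, whose velocity differs from that of the ions. This is the Hall effect, brought into magnetohydrodynamics by Lighthill \cite{Lighthill}. It is central to the theories of fast reconnection and of whistler turbulence, where collisions are mostly negligible. With all constants set to one, the ideal incompressible model is
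\begin{equation}\label{hall}
\begin{aligned}
&\pa_t u+u\cdot\na u+\na p=\kappa\,\curl B\times B,\\
&\pa_t B=\curl(v\times B),\qquad v:=u-\curl B,\\
&\Div u=\Div B=0.
\end{aligned}
\end{equation}
Here $B$ is the magnetic field, and $u$ and $v$ are the ion and electron velocities. The case $\kappa=1$ is the \emph{Hall-MHD system}. The case $\kappa=0$, in which we always take $u=0$, is the \emph{electron MHD system}. Much of the physical literature concerns two and a half dimensional solutions, which have three components but do not depend on $x_3$, in a periodic box; see for instance \cite{BSD}.

The Cauchy problem is well understood when a resistive term $\Delta B$ is added \cite{ADFL,CDL}, and a fractional diffusion of order larger than one is enough \cite{CWW}. In two and a half dimensions, recent works weaken the dissipation further: it may act on one of the two magnetic potentials only \cite{DB}, or be shared between them \cite{Peng}. All these proofs use diffusion to recover the derivative lost in the Hall term.

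Without resistivity, most results are negative. Jeong and Oh proved ill-posedness near stationary shear fields which vanish on a hypersurface, and near the zero solution \cite{JO1,JO3}; see also \cite{Dai}. There are existence results in axisymmetric classes where the second order terms disappear \cite{JKL}. Apart from these, the main positive result is the theorem of Jeong and Oh \cite{JO2} for electron MHD in $\R^3$. It rests on local smoothing, and requires all waves to escape to infinity. It gives no information in a periodic box, where the two and a half dimensional ideal problem has to our knowledge remained open, even near a uniform in-plane field.

We solve this problem here, for data of any size. The method has a point in common with the work of Gallagher and G\'erard-Varet \cite{GGV} on linearizations of the Taylor model of the geodynamo. In that work, a term which loses derivatives is removed by a normal form, built from the skew-symmetric operator of higher order which accompanies it.

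\subsection{The Hall term}
The domain $M$ is a product of three factors, each equal to $\R$ or $\T$. A \emph{datum} is a pair $(u_0,B_0)$ of divergence-free fields such that $u_0$ and $B_0-\bar B$ belong to $H^\infty=\bigcap_sH^s(M)$, for a constant vector $\bar B$. We say that a solution belongs to a given space when $(u,B-\bar B)$ does. The pressure is eliminated with the Leray projector $\PP$. We write $[a,b]=a\cdot\na b-b\cdot\na a$, so that
\begin{equation}\label{curlid}
\curl(a\times B)=[B,a]-(\Div a)B .
\end{equation}

No derivative is lost at the $L^2$ level. Let $(u,B)$ and $(u',B')$ be solutions in $L^\infty(0,T;H^4)$ with the same $\bar B$. Their difference $(w,b)=(u'-u,B'-B)$ solves
\begin{align*}
&\pa_tw+\PP(u'\cdot\na w+w\cdot\na u)=\kappa\,\PP(\curl b\times B+\curl B'\times b),\\
&\pa_tb+[v',b]=\curl\big((w-\curl b)\times B\big).
\end{align*}
In the energy estimate, the term quadratic in $\curl b$ vanishes, and the two terms containing both $w$ and $\curl b$ cancel. Hence
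\begin{equation}\label{stab}
\|(w,b)(t)\|_{L^2}\le e^{Ct}\|(w,b)(0)\|_{L^2},
\end{equation}
where $C$ depends only on the $H^4$ norms. In particular, solutions in $L^\infty(0,T;H^4)$ are unique.

The difficulty lies in the higher derivatives. The principal part $B\cdot\na\curl$ of the Hall term generates whistler waves, with dispersion relation $\pm(B(x)\cdot\xi)|\xi|$. The \emph{rays} are the trajectories of this Hamiltonian. As it is not elliptic, its conservation does not bound $|\xi|$. The theorem of \cite{JO2} states that electron MHD is locally well-posed in $\R^3$ under three assumptions: $B_0$ has no zero; $B_0-e_3$ belongs to a version of $H^s$, $s>7/2$, with $\ell^1$ summability in $x_3$; and every ray escapes to $x_3=\pm\infty$. An extension to Hall-MHD under the same assumptions on $B_0$ is announced there.

\subsection{Adapted frames and the planar case}
We call a function or a field \emph{planar} if $M=M_2\times\T$ and it does not depend on $x_3$. We write $B_\h=(B_1,B_2,0)$ and $B_\h^\perp=(-B_2,B_1,0)$. The following condition will replace the nontrapping of rays. It involves only the field lines.

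\begin{defi}\label{frame}
An \emph{adapted frame} for a datum $(u_0,B_0)$ is a triple of vector fields $z^0_1,z^0_2,z^0_3$, bounded with all their derivatives, such that
\begin{equation}\label{homol}
\inf_M|\det(z^0_1,z^0_2,z^0_3)|>0,\qquad [z_i^0,B_0]=c_i^0B_0+d_i^0e_3,
\end{equation}
with $c_i^0$, $d_i^0$ and $\Div z_i^0$ in $H^\infty$. We require either that all $d_i^0$ vanish, or that the datum and all $z_i^0,c_i^0,d_i^0$ be planar.
\end{defi}

\begin{Prop}\label{planarframe}
Every planar datum with $\inf|B_{0,\h}|>0$ has an adapted frame.
\end{Prop}
\begin{proof}
Take $z_1^0=B_{0,\h}$, $z_2^0=B_{0,\h}^\perp/|B_{0,\h}|^2$ and $z_3^0=e_3$. The determinant equals $1$, and $z_3^0$ commutes with $B_0$. For $i=1,2$, the vector $z_i^0\times B_{0,\h}$ is constant. By \eqref{curlid},
$$[z_i^0,B_0]=-(\Div z_i^0)B_{0,\h}+(z_i^0\cdot\na B_{0,3})e_3 .$$
This has the form \eqref{homol}. The coefficients are in $H^\infty$, since each of their terms contains a derivative of $B_0$.
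\end{proof}

\subsection{Statement of the main results}
All three theorems hold for both values of $\kappa$.

\begin{thm}\label{thm1}
Let $M_2$ be $\T^2$, $\T\times\R$ or $\R^2$, and let $(u_0,B_0)$ be a planar datum such that
\begin{equation}\label{nonull}
\inf|B_{0,\h}|>0 .
\end{equation}
Then there is $T>0$ such that \eqref{hall} has a unique solution in $C^\infty([0,T];H^\infty)$, and this solution is planar. The time $T$ depends only on upper bounds for $|\bar B|$, $(\inf|B_{0,\h}|)^{-1}$ and $\|(u_0,B_0-\bar B)\|_{H^{32}}$. For $k\ge15$, the norm of the solution in $L^\infty(0,T;H^k)$ is bounded in terms of these quantities and of $\|(u_0,B_0-\bar B)\|_{H^{2k+2}}$. The solution depends continuously on the datum in the $H^\infty$ topology.
\end{thm}

By mollification, the theorem also yields a unique solution in $L^\infty(0,T;H^k)$ for data of regularity $H^{2k+2}$, $k\ge15$. The same method applies to fully three-dimensional data.

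\begin{thm}\label{thm2}
Let $(u_0,B_0)$ be a datum on $\R^3$ with $\bar B=e_3$. Assume that no forward trajectory of $\dot x=B_0(x)$ is bounded, and that
\begin{equation}\label{decay}
\int_\R\sup_{x_1,x_2}|\pa^\gamma(B_0-e_3)|\,dx_3<\infty\quad\text{for all }\gamma .
\end{equation}
Then \eqref{hall} has a unique solution in $C^\infty([0,T];H^\infty)$ for some $T>0$.
\end{thm}

\begin{rmk}
A field which satisfies the assumptions of \cite{JO2} for every $s$ satisfies those of Theorem~\ref{thm2}, because the rays with $B_0\cdot\xi=0$ follow the field lines. The converse is false. In cylindrical coordinates, take $B_0=e_3+f(r,x_3)\pa_\theta$, with $f$ compactly supported in $\{r>0\}$ and equal to $r+2$ near $(r,x_3)=(1,0)$. All field lines escape, as $B_{0,3}=1$. The Hamiltonian is
$$(f\xi_\theta+\xi_3)\,(\xi_r^2+r^{-2}\xi_\theta^2+\xi_3^2)^{1/2}.$$
At $r=1$, $x_3=0$, $(\xi_r,\xi_\theta,\xi_3)=(0,1,-1)$, its only nonzero first derivative is the one in $\xi_\theta$. There is thus a periodic ray. On the other hand, our estimates lose derivatives between the datum and the solution, and we do not recover the low regularity of \cite{JO2}.
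\end{rmk}

Our last result shows that \eqref{nonull} cannot be relaxed to allow isolated nondegenerate zeros. It is not covered by \cite{JO1}, where the planar background fields vanish along curves. Call a planar datum on $\T^2$ \emph{symmetric} if its horizontal components are odd and its vertical components are even in $(x_1,x_2)$. In the Fr\'echet space of symmetric data, let $\mathcal X$ be the open set where $\det\na_\h B_{0,\h}(0)<0$. This means that the origin is a magnetic X-point.

\begin{thm}\label{thm3}
The data in $\mathcal X$ for which \eqref{hall} has a solution in $L^\infty(0,T;H^8)$ for some $T>0$ form a meagre subset of $\mathcal X$.
\end{thm}

We do not know whether the symmetry can be removed from this statement. Sections~\ref{sec2} and~\ref{sec3} contain the proof of Theorems~\ref{thm1} and~\ref{thm2}. Theorem~\ref{thm3} is proved in Section~\ref{sec4}, independently.

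\section{Preliminaries and reductions}\label{sec2}

\subsection{Computation of an adapted frame in $\R^3$}

\begin{Prop}\label{spaceframe}
Every datum as in Theorem~\ref{thm2} has an adapted frame.
\end{Prop}
\begin{proof}
Set $b=B_0-e_3$, and let $\varphi_s$ be the flow of $B_0$. Choose $R$ such that $|b|\le1/2$ outside the cube $(-R,R)^3$. There $\dot x_3\ge1/2$, so each trajectory meets the slab $\{|x_3|\le R\}$ during a single interval of time.

The lengths of these intervals are uniformly bounded. Indeed, an arc which stays in the slab for a time larger than $4R$ must meet the cube. All long arcs in the slab therefore lie in a fixed compact set. If there were arbitrarily long ones, a limit of their initial points would have a bounded forward trajectory.

Together with \eqref{decay}, this gives $\sup_x\int_\R|\pa^\gamma b|(\varphi_s(x))\,ds<\infty$ for all $\gamma$. By Gronwall's lemma and induction, each derivative of positive order of $\varphi_s$ is bounded uniformly in $(s,x)$. The first two components of $\varphi_s$ converge as $s\to+\infty$, pointwise and hence in $C^\infty_{loc}$. Their limits $\alpha_1,\alpha_2$ have bounded derivatives of all positive orders. Since $\det D\varphi_s=1$,
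$$B_0=(D\varphi_s)^{-1}B_0\circ\varphi_s=\na\varphi_{s,1}\times\na\varphi_{s,2}+(D\varphi_s)^{-1}\,b\circ\varphi_s .$$
Letting $s\to+\infty$, we obtain $B_0=\na\alpha_1\times\na\alpha_2$.

A zero of $B_0$ would be a bounded trajectory, so $\inf|B_0|>0$. Set
$$z_i^0=|B_0|^{-2}B_0\times\na\alpha_i\quad(i=1,2),\qquad z_3^0=B_0 .$$
The determinant equals $1$. For $i=1,2$ we have $z_i^0\times B_0=\na\alpha_i$, so \eqref{curlid} gives $[z_i^0,B_0]=-(\Div z_i^0)B_0$. Finally $\Div z_i^0=\na\alpha_i\cdot\curl(|B_0|^{-2}B_0)\in H^\infty$.
\end{proof}

\subsection{Reduction to a regularized system}
For a datum with an adapted frame, set
\begin{align*}
K_k:={}&|\bar B|+\|(u_0,B_0-\bar B)\|_{H^{2k}}+\|1/\det(z_1^0,z_2^0,z_3^0)\|_{L^\infty}\\
&+\sum_i\big(\|z_i^0\|_{W^{2k,\infty}}+\|(c_i^0,d_i^0,\Div z_i^0)\|_{H^{2k}}\big).
\end{align*}
Theorems~\ref{thm1} and~\ref{thm2} will follow from a single statement.

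\begin{Prop}\label{general}
If a datum has an adapted frame, then \eqref{hall} has a solution in $C^\infty([0,T];H^\infty)$, where $T>0$ depends only on an upper bound for $K_{15}$. For $k\ge15$, its norm in $L^\infty(0,T;H^k)$ is bounded in terms of $K_k$.
\end{Prop}

For $\eps\in(0,1]$ we use a regularization modelled on electron inertia:
\begin{equation}\label{reg}
\begin{aligned}
&\pa_tu+\PP(u\cdot\na u)=\kappa\,\PP\big((u-v)\times B\big),\\
&\pa_tB+[v,B]=0,\\
&(1-\eps\Delta)v=u-\curl B .
\end{aligned}
\end{equation}
For fixed $\eps$, the map $(u,B-\bar B)\mapsto v$ is bounded from $H^s$ to $H^{s+1}$. Thus \eqref{reg} consists of two transport equations with sources of order zero. The classical energy method for the Euler equations \cite{MB} gives a unique maximal solution, smooth in time with values in $H^\infty$, which continues as long as its $H^3$ norm is bounded. It is planar if the datum is. From now on $(u,B)$ denotes this solution.

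As for \eqref{hall}, the generalized vorticity $\Omega=\curl u+\kappa B$ of \cite{Turner} satisfies
\begin{equation}\label{vort}
\pa_t\Omega+[u,\Omega]=0 .
\end{equation}

We transport the frame by the flow of $v$. Let $z_i,c_i,d_i$ solve
$$\pa_tz_i+[v,z_i]=0,\qquad(\pa_t+v\cdot\na)c_i=(\pa_t+v\cdot\na)d_i=0,$$
with initial values $z_i^0,c_i^0,d_i^0$, and define
$$Z_0=\pa_t+v\cdot\na,\qquad Z_i=z_i\cdot\na\quad(i=1,2,3),\qquad X=B\cdot\na .$$
The flow preserves Lie brackets, and in the planar case it preserves $e_3$. With $c_0=d_0=0$, we therefore have
\begin{equation}\label{comm}
[Z_0,Z_\mu]=0,\qquad[Z_\mu,X]=c_\mu X+d_\mu\pa_3,\qquad0\le\mu\le3 .
\end{equation}
The flow also preserves volume, so $\Div z_i$ and $\det(z_1,z_2,z_3)$ are transported.

For a word $J=\mu_1\cdots\mu_n$ in the letters $0,1,2,3$, write $|J|=n$ and $Z^J=Z_{\mu_1}\cdots Z_{\mu_n}$. By \eqref{comm}, $Z^J$ maps transported functions to transported functions, and annihilates them if $J$ contains the letter $0$. Hence, for $k\ge15$,
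\begin{equation}\label{coeff}
\|Z^J(c_i,d_i,\Div z_i)(t)\|_{L^2\cap L^\infty}\le C(K_k),\qquad|J|\le k .
\end{equation}

\subsection{Norms and products}
Let $\Lambda=(1-\Delta)^{1/2}$ and $\Lambda_\eps=(1-\eps\Delta)^{1/2}$. We use three norms:
$$\|f\|_\cH=\|\Lambda^{-1}\Lambda_\eps f\|_{L^2},\quad\|f\|_\cB=\|\Lambda_\eps^{-1}f\|_{L^2},\quad\|f\|_\cF=\|\Lambda^{-1}\Lambda_\eps^{-1}f\|_{L^2}.$$
For $\eps=0$ they would be the norms of $H^{-1}$, $L^2$ and $H^{-1}$. Uniformly in $\eps$, both $\cH$ and $\cB$ lie between $L^2$ and $H^{-1}$, the latter embeds in $\cF$, and
\begin{equation}\label{embed}
\|f\|_\cB\simeq\|f\|_\cF+\|\na f\|_\cF,\qquad\|\eps\na^jf\|_\cF\lesssim\|f\|_\cH\quad(j\le2).
\end{equation}
Multiplication by a function of $W^{2,\infty}$ is bounded on these spaces, uniformly in $\eps$. Indeed, the norm of $\cH$ is equivalent to $\|f\|_{H^{-1}}+\sqrt\eps\|f\|_{L^2}$, and the dual norms of $\cB$ and $\cF$ are equivalent to $\|f\|_{H^j}+\sqrt\eps\|f\|_{H^{j+1}}$, with $j=0$ and $j=1$ respectively.

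Set $z_0=v$, $z_0^0=0$, $z=(z_\mu)_{0\le\mu\le3}$ and $\tilde z=z-z^0$. Then $\tilde z$ takes values in $H^\infty$. Until the end of Section~\ref{sec3}, $\pa^\gamma$ denotes a derivative in \emph{space and time}. Define
$$N_k(t)=\sum_{|\gamma|\le k}\big(\|\pa^\gamma\tilde z(t)\|_\cH+\|\pa^\gamma(B-\bar B)(t)\|_\cB+\|\pa^\gamma u(t)\|_{L^2}\big).$$
At $t=0$, the equations express each time derivative through at most two space derivatives, with bounds independent of $\eps$. Therefore
\begin{equation}\label{init}
N_k(0)\le C(K_k),\qquad N_{k-1}(t)\le N_{k-1}(0)+\int_0^tN_k .
\end{equation}

Fix $k\ge15$. In Section~\ref{sec3}, $C$ denotes a constant which depends increasingly on $K_k$ and on $N_{k-1}(t)$, and not on $\eps$. The quantity $N_k$ controls the derivatives of order at most $k-1$ of $\tilde z$, $B-\bar B$ and $u$ in $L^2$. Hence $N_{k-1}$ controls those of order at most $k-6$ in $W^{2,\infty}$. Since $(k+3)/2\le k-6$, we have the following rule.

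\medskip
\noindent\textbf{Product rule.} \emph{Consider a product of derivatives of $z^0$, $\tilde z$, $B-\bar B$ and $u$, of total order at most $k+3$, with at least one factor of the last three kinds. Among the latter, select one of highest order. Then all other factors are bounded by $C$ in $W^{2,\infty}$. In each of the spaces $L^2$, $H^{-1}$, $\cH$, $\cB$, $\cF$, the norm of the product is thus at most $C$ times that of the selected factor.}

\medskip
We apply it after substituting $z=z^0+\tilde z$ and $B=\bar B+(B-\bar B)$.

\subsection{General strategy}
We describe the argument formally, for $\eps=0$ and $u=0$. Let $A=X\curl$, which is skew-symmetric at leading order. When the equation is differentiated repeatedly, the commutators $[\pa_j,A]=(\pa_jB)\cdot\na\curl$ lose one derivative. In loose analogy with \cite{GGV}, we try to remove them by means of $A$ itself. We replace $\pa_j$ by $Z_j=\pa_j+Q_j$, where ideally $Q_j$ would solve the homological equation
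$$[A,Q_j]=[\pa_j,A].$$
An exact solution would provide first integrals of the ray flow, which we cannot expect in general. In \cite{GGV}, what the normal form leaves over is absorbed by diffusion. We have no diffusion, and proceed in two steps.

First, we solve the homological equation only on the set $\{B\cdot\xi=0\}$ where $A$ degenerates. This is the meaning of \eqref{comm}. The remainder then contains the factor $X$. As $\curl$ is elliptic on divergence-free fields, it is comparable to $A$, hence to $\pa_t$. It is harmless if a time derivative is counted like one space derivative, as in the theory of singular limits \cite{Schochet}. This choice causes the loss of regularity at $t=0$.

Second, the operators $Z_j$ depend on the solution and must be estimated with it. For this we take as unknowns the fields $\zeta=Z^Ix$, which are high derivatives of the position of the electrons. At leading order they solve $Z_0\zeta+\curl\curl(\zeta\times B)=0$, and the second term does not contribute to the $\dot H^{-1}$ energy because $\zeta\cdot(\zeta\times B)=0$.

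The use of transported vector fields goes back to Chemin \cite{Chemin}. The combination $Z^If-\zeta\cdot\na f$ which appears below is a form of Alinhac's good unknown \cite{Alinhac}.

\section{Normal form argument}\label{sec3}

\subsection{The new unknowns}
By induction on $n=|J|\ge1$,
\begin{equation}\label{expand}
Z^J=\sum_{1\le|\gamma|\le n}P_{J,\gamma}\,\pa^\gamma,
\end{equation}
where $P_{J,\gamma}$ is a polynomial in $z$ and its derivatives, whose monomials have total order $n-|\gamma|$. The coefficient of $\pa_t^n$ is a constant, equal to $0$ or $1$. The matrix $(P_{J,\gamma})_{|J|=|\gamma|=n}$ has a left inverse which is polynomial in $z$ and $1/\det(z_1,z_2,z_3)$, because $Z_0,\dots,Z_3$ is a frame of space-time.

Let $\zeta_J=Z^Jx$, that is $\zeta_\mu=z_\mu$ and $\zeta_{J\mu}=Z^Jz_\mu$. This is a polynomial in the derivatives of $z$, of total order $|J|-1$. Let $\zeta_J^0$ be the same polynomial evaluated on $z^0$. It vanishes if $J$ contains the letter $0$, and equals $\zeta_J|_{t=0}$ otherwise. We set $\tz_J=\zeta_J-\zeta_J^0$ and
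$$E_k^2=\sum_{|I|=k+1}\|\tz_I\|_\cH^2+\|\Omega-\kappa\bar B\|_{H^{k-1}}^2 .$$
The product rule gives $E_k\le C(1+N_k)$. In particular $E_k(0)\le C(K_k)$.

\subsection{Using the ellipticity of the curl}
We now prove the reverse inequality. We first record that
\begin{equation}\label{uweak}
\sum_{|\gamma|\le j+1}\|\pa^\gamma u\|_{H^{-1}}\le C(1+N_j),\qquad j\in\{k-1,k\}.
\end{equation}
Only $\pa_t^{j+1}u$ needs an argument. By \eqref{reg}, it is controlled by $\pa_t^j(u\otimes u)$ in $L^2$ and by $\pa_t^j((u-v)\times B)$ in $H^{-1}$, to which the product rule applies.

\begin{lem}\label{recover}
One has $N_k\le C(1+E_k)$.
\end{lem}
\begin{proof}
It suffices to treat derivatives of order exactly $k$.

\emph{The frame and the electron velocity.} Let $|J|=k$. Apply \eqref{expand} to $z_\mu$, and subtract the same identity for $z^0$. We find that
$$\tz_{J\mu}-\sum_{|\gamma|=k}P_{J,\gamma}\,\pa^\gamma\tilde z_\mu$$
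is a sum of products which contain $\tilde z$, and only through derivatives of order at most $k-1$. Its norm in $\cH$ is at most $C$. Using the left inverse, we get
\begin{equation}\label{zbound}
\|\pa^\gamma\tilde z\|_\cH\le C(1+E_k),\qquad|\gamma|\le k .
\end{equation}
In particular the derivatives of $v$ of order at most $k-1$ are bounded in $L^2$ by $C(1+E_k)$.

\emph{The magnetic field.} For $|\gamma|=k$, the field $\pa^\gamma B$ is divergence-free and
$$\curl\pa^\gamma B=\pa^\gamma u-\Lambda_\eps^2\pa^\gamma v .$$
By \eqref{uweak} with $j=k-1$ and by \eqref{zbound}, $\|\na\pa^\gamma B\|_\cF\le C(1+E_k)$. If $\pa^\gamma$ contains a space derivative, then $\|\pa^\gamma B\|_\cF\le C$. Otherwise
$$\|\pa_t^kB\|_\cF\lesssim\|\pa_t^{k-1}(v\times B)\|_\cB\le C(1+E_k).$$
By \eqref{embed}, $\|\pa^\gamma B\|_\cB\le C(1+E_k)$. The derivatives of $B-\bar B$ of order at most $k-1$ thus satisfy the same bound in $L^2$.

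\emph{The ion velocity.} From $\curl u=\Omega-\kappa B$ we get $\|u\|_{H^k}\le C(1+E_k)$. Now apply to the first equation of \eqref{reg} a derivative of order $k-1$ containing $l$ time derivatives. The nonlinear terms involve derivatives of $u$ of order at most $k$ with at most $l$ time derivatives, and derivatives of $v$ and $B$ of order at most $k-1$. The product rule and induction on $l$ conclude the proof.
\end{proof}

\subsection{The equation for the new unknowns}

\begin{Prop}\label{normalform}
Let $|I|=k+1$ and $\tz=\tz_I$. Then
\begin{equation}\label{zeq}
\Lambda_\eps^2\big(\pa_t\tz+[v,\tz]\big)+\curl[B,\tz]=F,
\end{equation}
with $\|F\|_\cF+\|\Div\tz\|_{H^{-1}}\le C(1+N_k)$.
\end{Prop}
\begin{proof}
Write $\zeta=\zeta_I$. Applying \eqref{expand} to the functions $x$ and $t$ shows that the first order part of $Z^I$ is $\zeta\cdot\na$. Thus
$$S:=Z^I-\zeta\cdot\na=\sum_{2\le|\gamma|\le k+1}P_{I,\gamma}\,\pa^\gamma,$$
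where the coefficients have order at most $k-1$. We apply $S$ to the third equation of \eqref{reg}:
\begin{equation}\label{Seq}
\begin{aligned}
\Lambda_\eps^2Sv+\curl SB=Su&+\sum_\gamma\na P_{I,\gamma}\times\pa^\gamma B\\
&-\eps\sum_\gamma\big(\Delta P_{I,\gamma}\,\pa^\gamma v+2\na P_{I,\gamma}\cdot\na\pa^\gamma v\big).
\end{aligned}
\end{equation}

\emph{The right-hand side.} We claim that it is bounded in $\cF$ by $C(1+N_k)$. For $Su$, this follows from \eqref{uweak} and the product rule. In the two sums the term $\pa^\gamma=\pa_t^{k+1}$ is absent, since its coefficient is constant. In the first sum, the selected factor is therefore a derivative of $\tilde z$ of order at most $k$, or a derivative of $B$ of order at most $k$ followed by at most one space derivative. In the second sum, it is a derivative of $\tilde z$ of order at most $k$ followed by at most two space derivatives. All these cases are covered by \eqref{embed}.

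\emph{The left-hand side.} Since $v=Z_0x$ and $B=Xx$, we have
$$Sv=\pa_t\zeta+[v,\zeta],\qquad SB=[B,\zeta]+r_I,\qquad r_J:=Z^JB-X\zeta_J .$$
The remainder $r_I$ is where the homological equation is used. For a nonempty word $J$ we have $d_\mu\pa_3\zeta_J=0$, by the last requirement of Definition~\ref{frame}. Hence \eqref{comm} gives
$$r_\mu=c_\mu B+d_\mu e_3,\qquad r_{\mu J}=Z_\mu r_J+c_\mu(Z^JB-r_J).$$
By induction, $r_I$ is a linear combination of terms $a\,e_3$ and $a\,Z^JB$ with $|J|\le k$. Here $a$ is a nonempty product of functions $Z^Lc_i$ or $Z^Ld_i$ with $|L|\le k$, and $a$ is one of the $c_i$ when $|J|=k$.

By \eqref{coeff}, $a$ is bounded in $L^2\cap L^\infty$. Expressing $\na$ in the frame shows also that $\|c_i\|_{W^{2,\infty}}\le C$. By \eqref{expand} and the product rule, $Z^JB$ is bounded by $C(1+N_k)$ in $L^2$ if $1\le|J|\le k-1$, and in $\cB$ if $|J|=k$. Therefore
$$\|\curl r_I\|_\cF\lesssim\|r_I\|_\cB\le C(1+N_k).$$

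\emph{Subtraction of $\zeta^0=\zeta_I^0$.} We may assume that $I$ does not contain the letter $0$. The field $\zeta^0$ is independent of time and bounded in $W^{1,\infty}$, so $[v,\zeta^0]$ and $[B-B_0,\zeta^0]$ are bounded by $C$ in $L^2$. So is $[B_0,\zeta^0]$, which equals $SB-r_I$ at $t=0$. As $\Lambda_\eps^2$ and $\curl$ are uniformly bounded from $L^2$ to $\cF$, we obtain \eqref{zeq} with the bound on $F$.

\emph{The divergence.} Write $I=J\mu$. Then
$$\Div\zeta=Z^J\Div z_\mu+\sum_{1\le|\gamma|\le k}\na P_{J,\gamma}\cdot\pa^\gamma z_\mu .$$
We subtract the same identity for $z^0$. The first terms are bounded by \eqref{coeff}, and vanish if $\mu=0$. The difference of the sums consists of products which contain $\tilde z$, through derivatives of order at most $k$. The product rule bounds them in $H^{-1}$.
\end{proof}

\subsection{The energy estimate}

\begin{Prop}\label{energy}
One has $\frac d{dt}E_k^2\le C(1+E_k^2)$.
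\end{Prop}
\begin{proof}
We take the $L^2$ scalar product of \eqref{zeq} with $g=\Lambda^{-2}\tz$. The time derivative gives $\frac12\frac d{dt}\|\tz\|_\cH^2$, and $|(F|g)|\le\|F\|_\cF\|\tz\|_\cH$. The term $\tz\cdot\na v$ contributes at most $C\|\tz\|_\cH^2$. For the transport term we use the identity $\Lambda_\eps^2\Lambda^{-2}=\eps+(1-\eps)\Lambda^{-2}$, together with $(v\cdot\na\tz|\tz)=0$ and
$$|(v\cdot\na\tz\,|\,g)|=|(\Delta g\,|\,v\cdot\na g)|\lesssim\|\na v\|_{L^\infty}\|\na g\|_{L^2}^2\le C\|\tz\|_\cH^2 .$$

There remains the Hall term $([B,\tz]\,|\curl g)$. Decompose $\tz=y+\na\pi$ with $y=\PP\tz$. By Proposition~\ref{normalform},
$$\|\na\pi\|_{L^2}\lesssim\|\tz\|_{H^{-1}}+\|\Div\tz\|_{H^{-1}}\le C(1+N_k).$$
The field $[B,\na\pi]$ differs from the gradient $\na(B\cdot\na\pi)$ by $O(|\na B||\na\pi|)$. Gradients are orthogonal to $\curl g$, so
$$|([B,\na\pi]\,|\curl g)|\le C(1+N_k)\|\tz\|_\cH .$$
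Next, $[B,y]=\curl(y\times B)$ and $\curl\curl g=y-\Lambda^{-2}y$. Since $(y\times B)\cdot y=0$,
$$|([B,y]\,|\curl g)|=|(y\times B\,|\,\Lambda^{-2}y)|\le C\|y\|_{H^{-1}}^2\le C\|\tz\|_\cH^2 .$$

Finally, the usual $H^{k-1}$ estimate for \eqref{vort} gives
$$\frac d{dt}\|\Omega-\kappa\bar B\|_{H^{k-1}}^2\le C\big(\|\Omega-\kappa\bar B\|_{H^{k-1}}^2+\|u\|_{H^k}^2\big).$$
We sum these inequalities and apply Lemma~\ref{recover}.
\end{proof}

\subsection{Conclusion}
Take $k=15$. By \eqref{init}, Lemma~\ref{recover} and Proposition~\ref{energy}, the function $Y=N_{14}+E_{15}^2$ satisfies
$$Y(t)\le Y(0)+\int_0^tG(Y(t'))\,dt',$$
where the increasing function $G$ and an upper bound for $Y(0)$ depend only on $K_{15}$. Hence $Y$ stays bounded up to a time $T=T(K_{15})$. As $Y$ controls the $H^3$ norm, the solution of \eqref{reg} exists on $[0,T]$ for every $\eps$. By Lemma~\ref{recover}, $N_{15}$ is bounded there.

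Let $k>15$, and suppose that $N_{k-1}\le C(K_{k-1})$ on $[0,T]$. Then Proposition~\ref{energy} is a linear differential inequality for $E_k^2$. With Lemma~\ref{recover}, it gives $N_k\le C(K_k)$ on the same interval.

All space-time derivatives of $(u,B-\bar B,v)$ are thus bounded in $L^\infty(0,T;L^2)$, uniformly in $\eps$. Along a sequence $\eps\to0$ we have convergence in $C^\infty_{loc}$, and weak convergence in $L^2$ of the quadratic terms. The limit satisfies $v=u-\curl B$, solves \eqref{hall}, and inherits the bounds with $\eps=0$. This proves Proposition~\ref{general}.

Theorem~\ref{thm2} follows from it, Proposition~\ref{spaceframe} and \eqref{stab}. For Theorem~\ref{thm1} we use the frame of Proposition~\ref{planarframe}, for which $K_k$ is controlled by $|\bar B|$, $(\inf|B_{0,\h}|)^{-1}$ and the $H^{2k+2}$ norm of the datum. If a sequence of planar data converges in $H^\infty$ to a datum satisfying \eqref{nonull}, the solutions eventually exist on a common interval and are bounded in every $H^k$. They converge in $L^2$ by \eqref{stab}, and in every $H^k$ by interpolation. \qed

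\section{Nonexistence at an X-point}\label{sec4}

We now prove Theorem~\ref{thm3}. The obstruction is a conservation law carried by the separatrix. We shall change its value by a thin perturbation, and show that a regular solution cannot accommodate this change.

\subsection{Reduction to a pair of solutions}
By uniqueness, a solution in $L^\infty(0,T;H^8)$ with a symmetric datum is planar and symmetric. Let $\mathcal A_m$ be the set of data in $\mathcal X$ which have a solution on $[0,1/m]$ bounded by $m$ in $H^8$. It is closed in $\mathcal X$, by compactness. We must show that its interior is empty. Assume that $(u_0,B_0)$ is an interior point, and set $T=1/m$.

We work on $\T^2$, write $\na^\perp=(-\pa_2,\pa_1)$, and denote by $|x|$ the distance to the origin. A symmetric solution has the form
$$B=\na^\perp\psi+\phi\,e_3,\qquad u=\na^\perp\theta+u_3e_3,$$
with even functions $\psi,\phi,\theta,u_3$, normalized by $\psi(t,0)=\theta(t,0)=0$. Then $v_\h=\na^\perp(\theta+\phi)$ and $v_3=u_3-\Delta\psi$. With $Z_0$ and $X$ as before, the induction equation becomes
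\begin{equation}\label{pot}
Z_0\psi=0,\qquad Z_0\phi=Xv_3 .
\end{equation}
Both $v_\h$ and $B_\h$ vanish at the origin, so $\phi(t,0)$ is constant. Subtracting a constant from $\phi$ changes only the pressure, and we assume that $\phi(t,0)=0$.

We may also assume that the origin is the only critical point of $\psi_0$ on its level. To arrange this, add to $\psi_0$ a small multiple $\delta$ of an even bump function, equal to $1$ near the origin and supported in a ball containing no other critical point. For small $\delta$ the critical points do not change. By Sard's theorem we can take for $\delta$ a regular value of $\psi_0$, and we then normalize again.

The component of $\{\psi_0=0\}$ through the origin now consists of that point and of two homoclinic orbits of $B_{0,\h}$, exchanged by $x\mapsto-x$. Let $\ell_0(s)$, $s\in\R$, be one of them. If $\Phi_t$ is the flow of $v_\h$, then $\ell_t=\Phi_t\circ\ell_0$ is a homoclinic orbit of $B_\h(t)$, and $|\ell_t(s)|\lesssim e^{-c|s|}$. For a function evaluated at $(t,\ell_t(s))$, the derivatives $\pa_t$ and $\pa_s$ correspond to $Z_0$ and $X$. In what follows, integrands in $ds$ are evaluated at this point. By \eqref{pot},
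\begin{equation}\label{casimir}
\Gamma:=\int_\R\phi\,ds=\int_{\ell_t}\frac\phi{|\na\psi|}\,dl\quad\text{does not depend on }t,
\end{equation}
where $dl$ is arc length. The two orbits give the same value.

Choose a smooth even function $f_*$, supported near $\pm\ell_0(0)$ where $\na\psi_0\ne0$, with $\int f_*(\ell_0(s))\,ds=1$. Let $\varrho\in C_c^\infty((-1,1))$ equal $1$ near $0$. We perturb the datum by
$$\eta\,f_*\,\varrho(\psi_0/h)\,e_3\quad\text{in }B_0,\qquad\eta=h^r,\quad h\to0 .$$
For $r$ fixed large enough, the new datum belongs to $\mathcal A_m$ when $h$ is small. We denote its solution with primes. Evaluating \eqref{casimir} at $t=0$ gives
\begin{equation}\label{gap}
\Gamma'-\Gamma=\eta .
\end{equation}

Set $U=(u'-u,B'-B)$. By \eqref{stab}, $\|U\|_{L^2}\lesssim\eta h^{1/2}$ on $[0,T]$, while $\|U\|_{H^8}\le2m$. Fix $q>2$ with $(2r+1)/q>r$. Interpolation gives, uniformly in time,
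\begin{equation}\label{small}
\|U\|_{L^q}=o(\eta),\qquad\rho^2=o(\eta),\quad\text{where }\rho:=\sup_t\|U\|_{C^2}\lesssim\sup_t\|U\|_{H^4}.
\end{equation}
Let $\chi=\psi'-\psi$, $f=\phi'-\phi$, $\vartheta=\theta'-\theta$ and $g=\vartheta+f$. These functions are even and vanish at the origin. By Morrey's inequality,
\begin{equation}\label{morrey}
|\chi|+|\vartheta|\le o(\eta)\,|x|^{1-2/q}.
\end{equation}
Subtracting the two systems \eqref{pot}, we find
\begin{align}
Z_0\chi&=Xg+O(\rho^2|x|^2),\label{eqchi}\\
Z_0f&=X(u_3'-u_3-\Delta\chi)+\na^\perp\chi\cdot\na v_3+\na^\perp\phi\cdot\na g+O(\rho^2).\label{eqf}
\end{align}

\subsection{Traces on the separatrix}
Call $\omega(t,s)$ a \emph{weight} if it is $C^1$, independent of $h$, zero for $t$ near $0$ and $T$, and if $\omega$, $\pa_t\omega$, $\pa_s\omega$ grow at most polynomially in $s$.

\begin{lem}\label{traces}
For every weight $\omega$,
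$$\iint\omega\,f\,ds\,dt=o(\eta),\qquad\iint\omega\,\na\chi\cdot\na\psi\,ds\,dt=o(\eta).$$
\end{lem}
\begin{proof}
Let $W(t,s)=\int_0^s\omega(t,s')\,ds'$. Since $g$ vanishes at the origin, we can integrate by parts in $s$. Using \eqref{eqchi}, then \eqref{small} and \eqref{morrey}, we get
\begin{equation}\label{traceg}
\iint\omega\,g=-\iint W\,Xg=\iint\pa_tW\,\chi+O(\rho^2)=o(\eta).
\end{equation}
The contribution of $\vartheta$ is $o(\eta)$ by \eqref{morrey}, which proves the first claim.

For the second claim, we extend $W$ off the orbit. For small $\sigma_0$, the map
$$(s,\sigma)\mapsto\ell_0(s)+\sigma\na\psi_0(\ell_0(s)),\qquad s\in\R,\quad|\sigma|<\sigma_0,$$
parametrizes a neighbourhood of the orbit which meets $\{\psi_0=0\}$ only along it. Near the origin this neighbourhood consists of two thin sectors. The derivatives of the map are $O(|x|)$ and its Jacobian is comparable to $|x|^2$. Hence $|\na^j(s,\sigma)|\lesssim|x|^{-j}$ for $j=1,2$, and $|s|\lesssim1+|\log|x||$. Define $\Theta$ by
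$$\Theta(t,\Phi_t(x))=W(t,s)\,\varrho(\sigma/\sigma_0),$$
and by zero outside this neighbourhood. Up to powers of $1+|\log|x||$, the functions $\Theta$, $Z_0\Theta$, $X\Theta$ are bounded, and $\na\Theta$, $\na X\Theta$ are $O(|x|^{-1})$. All of them are therefore bounded in $L^{q'}$, as $q'<2$. On the orbit, $\Theta=W$ and $X\Theta=\omega$.

Multiply \eqref{eqf} by $\Theta$, and integrate over $t\in[0,T]$ and $x\in D_t=\{\psi(t)>0\}$. The domain $D_t$ is transported by $v_\h$, and $B_\h$ is tangent to its boundary. We can thus move $Z_0$ and $X$ onto $\Theta$ without boundary terms. A small circle around the origin contributes nothing in the limit, here or below. On $\ell_t$ the outer normal satisfies $n\,dl=-\na\psi\,ds$, so
\begin{align*}
-\int_{D_t}\Theta\,X\Delta\chi&=-\int_{D_t}\na X\Theta\cdot\na\chi-\int_\R\omega\,\na\chi\cdot\na\psi\,ds,\\
\int_{D_t}\Theta\,\na^\perp\phi\cdot\na g&=-\int_{D_t}g\,\na^\perp\phi\cdot\na\Theta+\int_\R(W\,X\phi)\,g\,ds .
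\end{align*}
Every remaining integral over $D_t$ is $O(\|U\|_{L^q}+\rho^2)=o(\eta)$. Moreover $W\,X\phi$ is a weight, since $X^2\phi$ and $Z_0X\phi=X^2v_3$ are bounded. By \eqref{traceg}, the last line integral is $o(\eta)$ after integration in time. The second claim follows.
\end{proof}

\subsection{Variation of the invariant}

\begin{lem}\label{variation}
Uniformly in $t\in[0,T]$,
$$\Gamma'-\Gamma=\int_\R\Big(f-\frac\phi{|\na\psi|^2}\,\na\chi\cdot\na\psi\Big)ds+o(\eta).$$
\end{lem}
\begin{proof}
Fix $t$, and set $\psi^\tau=\psi+\tau\chi$ and $\phi^\tau=\phi+\tau f$ for $\tau\in[0,1]$. On a neighbourhood of $\{\psi=0\}$ of fixed size, we have $|\na\psi^\tau|\simeq|x|$ when $h$ is small. By evenness, $\chi$ and $f$ are $O(\rho|x|^2)$ and their gradients are $O(\rho|x|)$. The same holds for $\phi^\tau$ with $\rho$ replaced by $1$.

On this neighbourhood the field $V=-\chi\na\psi^\tau/|\na\psi^\tau|^2$ has Lipschitz norm $O(\rho)$. Its flow in $\tau$ fixes the origin and is $O(\rho)$ close to the identity in Lipschitz norm. It carries $\ell_t$ to a homoclinic loop $\ell^\tau$ in $\{\psi^\tau=0\}$. Let $G^\tau=\phi^\tau/|\na\psi^\tau|$. The integral of $G^\tau$ along $\ell^\tau$ equals $\Gamma$ at $\tau=0$ and $\Gamma'$ at $\tau=1$. Since $V$ is normal to $\ell^\tau$,
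$$\frac d{d\tau}\int_{\ell^\tau}G^\tau\,dl=\int_{\ell^\tau}\big(\pa_\tau G^\tau+V\cdot\na G^\tau-G^\tau\,V\cdot\mathbf k\big)dl,$$
where $\mathbf k$ is the curvature vector. We have $|G^\tau|\lesssim|x|$, $|\na G^\tau|\lesssim1$ and $|\mathbf k|\lesssim|x|^{-1}$. The last two terms thus contribute at most $C\int_{\ell^\tau}|\chi|\,|x|^{-1}dl$, which is $o(\eta)$ by \eqref{morrey}. Finally,
$$\pa_\tau G^\tau=\frac f{|\na\psi^\tau|}-\frac{\phi^\tau\,\na\chi\cdot\na\psi^\tau}{|\na\psi^\tau|^3}$$
has Lipschitz norm $O(\rho)$, and differs from its value at $\tau=0$ by $O(\rho^2)$. Setting $\tau=0$ in this function and in the curve costs $O(\rho^2)=o(\eta)$. As $dl=|\na\psi|\,ds$, the lemma follows.
\end{proof}

\subsection{Conclusion}
Let $a\in C_c^\infty((0,T))$ have integral $1$. The function $a(t)\,\phi/|\na\psi|^2$, evaluated on the orbit, is a weight. Indeed $\phi$ and $v_3$ are even, so $\phi$, $X\phi$ and $Z_0\phi=Xv_3$ are $O(|x|^2)$, while $XB_\h$ and $Z_0B_\h=Xv_\h$ are $O(|x|)$.

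We multiply the identity of Lemma~\ref{variation} by $a(t)$ and integrate in time. Lemma~\ref{traces} gives $\Gamma'-\Gamma=o(\eta)$, which contradicts \eqref{gap}. Each $\mathcal A_m$ is therefore nowhere dense, and Theorem~\ref{thm3} follows. \qed

\end{document}
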